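\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\Ci}{\mathcal{C}^{\infty}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ff}{\mathsf{f}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\crit}{\operatorname{crit}}

\title{A spectral characterization of the cat maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Lefschetz formula of Charles gives the characters of a quantized
symplectomorphism in terms of its periodic points. We solve the inverse problem
for the cat maps, in every dimension. If an Anosov symplectomorphism of a compact
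K\"ahler manifold, quantized with the half-form bundle adapted to its unstable
distribution, has the spectrum of a quantum cat map, then the manifold is a finite
quotient of a torus and the map is smoothly conjugate to an affine one. This follows
from an arithmetic rigidity theorem: an Anosov symplectomorphism is affine if and
only if the action differences of its points of period $m$ have a common denominator
at most exponential in $m$. The exponential bound is optimal.
\end{abstract}

Let $M$ be a compact connected K\"ahler manifold, $L$ a prequantum bundle and
$\Phi_L$ a prequantum bundle automorphism above a symplectomorphism $\Phi$. Given
a lift of $\Phi$ to a half-form bundle $\delta$, Charles \cite{Ch} constructs
unitary operators $T_k$ of $H^0(M,L^k\otimes\delta)$ and shows that, when the fixed
points of $\Phi^m$ are nondegenerate,
\begin{equation}\label{eq:trace}
\Tr (T_k^m)=\sum_{x=\Phi^m(x)}
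\frac{\iota_{x,m}\,u_{x,m}^k}{|\det(\id-T_x\Phi^m)|^{1/2}}+O(k^{-1}).
\end{equation}
Here the \emph{phase} $u_{x,m}$ is the eigenvalue of $\Phi_L^m$ on $L_x$, that is
the exponential of the action of the orbit, and $\iota_{x,m}$ is a root of unity
given by an index. One would like to know to what extent these characters determine
the classical system.

The first systems to test are the cat maps, the hyperbolic affine symplectomorphisms
of tori. Their actions are rational \cite{Ke}, and their quantizations have
arithmetic features not expected of other chaotic systems: finite order \cite{HB},
Hecke symmetries \cite{KR}, scarred eigenstates \cite{FND}. We prove that among
Anosov maps, the arithmetic of the actions already forces linearity.

Say that $\Phi$ is \emph{affine} if some diffeomorphism from $M$ to a compact flat
manifold $\R^{2n}/\Pi$ carries $\Phi$ to an affine map and the symplectic form to
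a constant form. Let $N_m\leqslant\infty$ be the least positive integer $N$ such that
$u_{x,m}^N$ is the same for all fixed points $x$ of $\Phi^m$. For a $\Ci$ Anosov
symplectomorphism $\Phi$, our results are the following.
\begin{itemize}
\item $\Phi$ is affine if and only if there is $C$ such that
$$N_m\leqslant e^{Cm},\qquad m=1,2,\ldots$$
\item Assume that $\delta$ is adapted to $\Phi$. Then $\Phi$ is affine if and only
if each sequence $k\mapsto|\Tr (T_k^m)|$ is asymptotically periodic, with a period
at most exponential in $m$. In particular, if the $T_k$ are isospectral to the
quantization of a cat map, then $\Phi$ is affine.
\item The first assertion becomes false if $e^{Cm}$ is replaced by any sequence
growing faster than all exponentials.
\end{itemize}
These are theorems \ref{th:main} and \ref{th:spec} and proposition \ref{pr:sharp}.
Nothing is assumed on the topology of $M$, on the Lyapunov exponents or on the
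regularity of the invariant foliations, and the periodic orbits are not marked.
An adapted half-form bundle always exists, and for a cat map the trivial bundle is
one; its role is to prevent cancellations in (\ref{eq:trace}). We do not know how to
treat the other half-form bundles, nor how to remove the Anosov assumption.

The known characterizations of the affine Anosov maps rest on data of a differentiable
nature: the regularity of the foliations \cite{HK,BL} or of a conjugacy \cite{KSW},
or the derivatives at the periodic points \cite{DG}. See also \cite{GR} for the
symplectic case, and \cite{OA} for the characterization of locally symmetric spaces
by their entropy. We are not aware of an earlier characterization by the actions or
by the quantum spectrum, even on the two-torus. The closest statement in spirit is
Milnor's conjecture on rational maps with integer multipliers, proved by Ji and
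Xie \cite{JX}.

As in \cite{JX,BDKL,Go}, we expand the invariants of periodic orbits which accumulate
on homoclinic orbits. A determinant argument, of the kind used by Borel \cite{Bo} and
by Bombieri and Pila \cite{BP}, shows that the area of the rectangles bounded by stable
and unstable leaves is a kernel of finite rank, to infinite order at one periodic
point. The first variations of this kernel are the templates of \cite{TZ}. The main
step is to turn this formal property into an exact one, although the foliations are
only H\"older and the expansion rates are arbitrary. For this we show that the jets of
the stable leaves form an approximately self-similar subset of a vector space, and we
iterate a three balls inequality on it. The use of polynomial inequalities on an
irregular set is reminiscent of \cite{Pl}.

The paper is organized as follows. Section \ref{s:area} is local and concerns a
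hyperbolic fixed point. The arithmetic is in section \ref{s:phases}. Sections
\ref{s:homo} and \ref{s:hol} contain the passage from the formal to the exact
statement. The rigidity theorem is proved in section \ref{s:rig} and applied to
quantization in section \ref{s:quant}. The examples showing optimality are in
appendix \ref{s:app}.

\section{Areas near a hyperbolic fixed point}\label{s:area}

\subsection{Contractions}\label{s:contr}

A \emph{contraction} is a diffeomorphism $\kappa$ of a manifold $J$ with a fixed
point $o$ which attracts every orbit and where the eigenvalues of $T_o\kappa$ have
modulus less than $1$. A function on $J$ is \emph{finite} if its pull-backs by the
powers of $\kappa$ span a finite dimensional space. Along an orbit, a finite function
is an exponential polynomial $j\mapsto\sum P_\nu(j)\nu^j$ with $\nu\neq0$. So a finite
function vanishing to infinite order at $o$ is zero.

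By Sternberg's theorem \cite{St}, $\kappa$ is smoothly conjugate near $o$ to a
polynomial map having only resonant terms. The conjugacy extends by iteration to a
global system of \emph{normal coordinates}. The smooth finite functions are the
polynomials in these coordinates, since their Taylor series are polynomials. They
form a graded algebra $\bigoplus_{w\geqslant0}\cP_w$, where $\cP_w$ is the finite
dimensional space on which the eigenvalues of $\kappa^*$ have modulus $e^{-w}$.
We call $w$ the weight.

\subsection{Jets of Lagrangian submanifolds}

Let $F$ be a symplectomorphism with a hyperbolic fixed point $p$. Its unstable and
stable manifolds $W^u$ and $W^s$ are Lagrangian. Choose coordinates centered at $p$
such that $\om=\sum dq_i\wedge d\xi_i$ and locally $W^u=\{\xi=0\}$, $W^s=\{q=0\}$.

Let $J^u_r$ be the manifold of $r$-jets of Lagrangian germs $D$ based at a point of
$W^u$ and transverse to $W^u$. Define $J^s_r$ symmetrically, with germs denoted by
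$D'$. When the base points are close to $p$,
$$D=\{q=\nabla G(\xi)\},\qquad D'=\{\xi=\nabla G'(q)\},\qquad G(0)=G'(0)=0,$$
and the jets are the Taylor polynomials of degree $r+1$ of $G$ and $G'$. By the
inclination lemma, $F^{-i}D$ tends to the local stable manifold in the $\Ci$ topology.
The linearization of $F^{-1}$ at the jet of $W^s$ is $\dot G\mapsto\dot G\circ F|_{W^s}$.
So $F^{-1}$ is a contraction of $J_r^u$, and likewise $F$ is a contraction of $J^s_r$.

Let $\cP^u$ and $\cP^s$ be the unions over $r$ of the corresponding algebras. The
generators added at order $r$ have weights tending to infinity with $r$. Hence the
elements of weight at most $T$ form a finite dimensional space, for any $T$.

\subsection{The formal area}

When $D$ and $D'$ are close to $W^s$ and $W^u$, they bound with these two manifolds a
small quadrilateral. Its symplectic area is the critical value
\begin{equation}\label{eq:crit}
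a(D,D')=\crit_{q,\xi}\bigl(G(\xi)+G'(q)-q\cdot\xi\bigr).
\end{equation}
For arbitrary germs and large $j$, set $a^{(j)}(D,D')=a(F^{-i}D,F^{j-i}D')$ with
$i=\lfloor j/2\rfloor$. By a \emph{derivation of weight $w>0$} of a graded algebra we
mean a linear form which vanishes on the components of weight different from $w$ and
on the products of two elements of positive weight.

\begin{lem}\label{l:formal}
There exist $a_w\in\cP^u_w\otimes\cP^s_w$, $w>0$, satisfying
$a_w(F^{-1}D,D')=a_w(D,FD')$ and the following.
\begin{enumerate}
\item For any $T$ there is $T'>T$ such that
$$a^{(j)}(D,D')=\sum_{w\leqslant T}a_w(F^{-j}D,D')+O(e^{-T'j}).$$
This is uniform on families for which the generating functions of $F^{-i}D$ and $F^iD'$,
$i\geqslant0$, are bounded in $\Ci$.
\item For any nonzero derivation $\partial$ of weight $w$ of $\cP^u$, the function
$(\partial\otimes\id)a_w$ is a nonzero polynomial in the normal coordinates of the
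base point of $D'$.
\end{enumerate}
\end{lem}

\begin{proof}
Replacing $G$ and $G'$ in (\ref{eq:crit}) by their Taylor polynomials gives a smooth
function $b_r$ near the origin of $J^u_r\times J^s_r$. If the base points are within
$\rho$ of $p$, the critical point is $O(\rho)$, so $a-b_r=O(\rho^{r+2})$. Consequently
$b_{r+1}-b_r$ vanishes to order $r+2$ at the origin. So does
$b_r(F^{-1}\cdot,\cdot)-b_r(\cdot,F\cdot)$, because $F$ preserves areas. Thus the
component of weight $(w,w')$ of the Taylor series of $b_r$ is independent of $r$ for
large $r$, and it satisfies the stated invariance. Comparing moduli of eigenvalues,
it vanishes unless $w=w'$. This defines $a_w$. The jets of $F^{-i}D$ and $F^{j-i}D'$
tend exponentially to the origin, the base points at a rate independent of $r$. Taylor's
formula for $b_r$, with $r$ large, gives the first assertion.

A derivation $\partial\neq0$ is a compatible sequence of tangent vectors at the origins
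of the $J^u_r$, that is a nonzero formal series $\dot G(\xi)$ without constant term.
For $G=0$ the critical point is $q=0$, $\xi=y$, where $y=\nabla G'(0)$ is the base point
of $D'$. So the derivative of (\ref{eq:crit}) in the direction $\dot G$ is $\dot G(y)$.
Hence $(\partial\otimes\id)a_w=\dot G(y)$ as formal series. This series has pure weight
$w$, so it is a polynomial in the normal coordinates of $W^s$.
\end{proof}

We will speak of the \emph{expansion} of a sequence when it has an asymptotic expansion
as in the first assertion, the term of weight $w$ being an exponential polynomial whose
frequencies have modulus $e^{-w}$. Such an expansion is unique and is compatible with
sums and products.

\section{Phases of the periodic points}\label{s:phases}

\subsection{Anosov symplectomorphisms}\label{s:anosov}

From now on $(M,\om)$ is a compact connected K\"ahler manifold of real dimension $2n$,
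$L$ has curvature $\frac1i\om$, and $\Phi$ is a $\Ci$ Anosov symplectomorphism with a
lift $\Phi_L$. We use the following standard facts, cf.\ \cite{KH}. The stable and
unstable leaves are Lagrangian. Their plaques are bounded in $\Ci$ and depend H\"older
continuously on the point, for the $\mathcal C^0$ norm and hence, by interpolation, for
every $\mathcal C^r$ norm. The local holonomies are H\"older. Since $\Phi$ preserves a
volume, it is topologically mixing. So after $O(|\log\ep|)$ iterations, an unstable ball
of radius $\ep$ meets any given local stable manifold, and symmetrically.

A \emph{rectangle} is a continuous map from a square to $M$ sending the horizontal
segments into unstable leaves and the vertical ones into stable leaves. Its \emph{area}
is the integral of $\om$ over a smooth square homotopic to it, the corners being fixed and
the sides staying in their leaves. The area is additive and invariant under $\Phi$.

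We will consider the following weakening of the bound $N_m\leqslant e^{Cm}$.
\begin{itemize}
\item[(A)] There are a constant $C$ and integers $1\leqslant k_m\leqslant e^{Cm}$ such
that the maximum of $|u_{x,m}^{k_m}-u_{y,m}^{k_m}|$, over the fixed points $x,y$ of
$\Phi^m$, is $O(e^{-Km})$ for every $K$.
\end{itemize}

\subsection{Affine maps}

The next proposition is essentially known, cf.\ \cite{Ke}.

\begin{prop}\label{pr:affine}
If $\Phi$ is affine, then $N_m\leqslant e^{Cm}$ for some $C$. If moreover $M$ is a torus
and $A$ is the linear part of $\Phi$, then $N_m$ divides $2\det(\id-A^m)$.
\end{prop}

\begin{proof}
Assume first that $M$ is a torus and put $d=|\det(\id-A^m)|$. Let $x$ and $y=x+v$ be
fixed by $\Phi^m$. Then $\lambda=A^mv-v$ and $dv$ are lattice vectors. Up to orientation,
$u_{y,m}/u_{x,m}$ is the holonomy of $L$ along the loop formed by the segment from $x$ to
$y$ and its image. It is therefore $\chi(\lambda)e^{\pm i\om(v,\lambda)/2}$, where
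$\chi(\lambda)$ is the holonomy of the straight loop at $x$ with displacement $\lambda$.
Since $\om$ takes values in $2\pi\Z$ on the lattice, $\chi^2$ is a character. It is
invariant under $A^m$, so $\chi^{2d}=1$. Hence $(u_{y,m}/u_{x,m})^{2d}=1$.

In general $\Phi$ lifts to a torus covering $M$ with $s$ sheets. The points above a fixed
point of $\Phi^m$ have period $s!\,m$, and we apply the previous case.
\end{proof}

\subsection{Finiteness of the formal area}

Until the end of section \ref{s:hol} we assume (A). This condition passes to the powers
of $\Phi$, so we may also assume that $\Phi$ has a fixed point $p$. Denote by $W^u$, $W^s$
its invariant manifolds, by $|x|$ and $|y|$ the norms of $x\in W^u$ and $y\in W^s$ in
normal coordinates, and by $W^u_0$, $W^s_0$ two small balls around $p$. Let $\Delta(x,y)$
be the area of the rectangle with corners $p$, $x$ and $y$. It is defined on
$W_0^u\times W^s_0$ and on the iterates of this set, and
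$\Delta(\Phi^{-1}x,y)=\Delta(x,\Phi y)$.

We view $a_w$ as a function on $W^u\times W^s$ by evaluating it on the stable leaf of $x$
and the unstable leaf of $y$. Write it as $\langle f_w(x),g_w(y)\rangle$, where the values
of $f_w$ span a space $E_w$ and those of $g_w$ span $E_w^*$. By invariance,
\begin{equation}\label{eq:La}
f_w\circ\Phi^{-1}=\La f_w,\qquad g_w\circ\Phi=\La^*g_w
\end{equation}
for an automorphism $\La$ of $E_w$ whose eigenvalues have modulus $e^{-w}$. As these
moduli are distinct, the values of $(f_w)_{w\leqslant T}$ on any neighborhood of $p$ span
$\bigoplus_{w\leqslant T}E_w$. The same holds for $(g_w)_{w\leqslant T}$.

\begin{prop}\label{pr:finite}
Only finitely many $E_w$ are nonzero.
\end{prop}

\begin{proof}
We apply section \ref{s:area} to $F=\Phi\times\Phi^{-1}$, acting on $M\times M^-$ with the
fixed point $(p,p)$. Its unstable manifold is $W^u\times W^s$ and its stable manifold is
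$W^s\times W^u$. Let $w_1\leqslant w_2\leqslant\ldots$ be the positive weights of $\cP^u$
for this map, repeated with multiplicity. They tend to infinity. So for $R$ large,
\begin{equation}\label{eq:R}
w_1+\cdots+w_R>4CR,
\end{equation}
with $C$ the constant in (A).

Let $\Gamma_l$ be the graph of $\Phi^l$, so that $F^{-1}\Gamma_l=\Gamma_{l+2}$. For
$z\in W^u\cap W^s$, let $D_l(z)$ be the germ of $\Gamma_l$ at $(z,\Phi^lz)$ and $D'_l(z)$
the germ of $\Gamma_{-l}$ at $(z,\Phi^{-l}z)$. They are transverse to $W^u\times W^s$ and
$W^s\times W^u$ respectively. Fix homoclinic points $x_1,\ldots,x_R\in W^u_0$ and
$y_1,\ldots,y_R\in W^s_0$, put $x_0=y_0=p$, and set
$$c_{\alpha\beta}=a^{(j)}\bigl(D_l(x_\alpha),D'_l(y_\beta)\bigr),\qquad
X_l(j)=(c_{\alpha\beta}-c_{\alpha0}-c_{0\beta}+c_{00})_{1\leqslant\alpha,\beta\leqslant R}.$$

Fix $l$ and let $m=2l+2j$. Each side of the quadrilateral defining $c_{\alpha\beta}$
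carries a flat unit section of $L\boxtimes\overline L$, given on the graphs by the powers
of $\Phi_L$. The holonomy $e^{\pm ic_{\alpha\beta}}$ is the product of the ratios of these
sections at the four corners. At the corner where the two graphs meet, the ratio is the
phase of a fixed point of $\Phi^m$. Each of the other three depends on at most one of the
indices $\alpha,\beta$. So by (A), the entries of $k_mX_l(j)$ belong to $2\pi\Z$ up to
errors decaying faster than any exponential of $j$.

By lemma \ref{l:formal}, $X_l(j)$ is within $O(e^{-w_ij/2})$ of a matrix of rank less
than $i$. Multiplying the singular values and using (\ref{eq:R}), we get
$k_m^R\det X_l(j)\to0$. This number is close to $(2\pi)^R\Z$ in the same strong sense as
before. Hence $\det X_l(j)$ decays faster than any exponential, and its expansion vanishes.

Now let $l\to\infty$. By the inclination lemma for graphs, the jets of $D_l(x)$ tend to
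those of $W^s\times W^u$ at $(x,p)$, and the jets of $D'_l(y)$ tend to those of
$W^u\times W^s$ at $(y,p)$. For these product germs, $a^{(j)}$ is $\Delta(\Phi^{-j}x,y)$,
which vanishes if $x$ or $y$ is $p$. Each term of the expansion of $\det X_l(j)$ is a
continuous function of finitely many jets. So the expansion of
\begin{equation}\label{eq:det}
\det\bigl(\Delta(\Phi^{-j}x_\alpha,y_\beta)\bigr)_{1\leqslant\alpha,\beta\leqslant R}
\end{equation}
vanishes.

Suppose the proposition is false. Choose $T$ such that $R=\sum_{w\leqslant T}\dim E_w$
satisfies (\ref{eq:R}). Since the homoclinic points are dense in $W^u$ and $W^s$, we can
choose them so that the vectors $(f_w(x_\alpha))_{w\leqslant T}$ form a basis, as well as
the vectors $(g_w(y_\beta))_{w\leqslant T}$. By lemma \ref{l:formal}, (\ref{eq:det}) is a
nonzero constant times
$$\det\bigl(\La^j+O(e^{-T'j})\bigr)=(\det\La)^j(1+o(1)),$$
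where $\La$ acts on $\bigoplus_{w\leqslant T}E_w$. This is a contradiction.
\end{proof}

Set $E=\bigoplus E_w$, $f=(f_w)$ and $g=(g_w)$. By lemma \ref{l:formal} and the
invariance of $\Delta$, we have on $W^u_0\times W^s_0$
\begin{equation}\label{eq:flat}
\Delta(x,y)=\langle f(x),g(y)\rangle+O\bigl(\min(|x|,|y|)^\infty\bigr).
\end{equation}
Let $V$ be the space of functions on $W^u$ spanned by $1$ and the components of $f$. We fix
a norm on it.

\section{Homoclinic points}\label{s:homo}

In this section and the next one, $\ep$ is a small parameter and the estimates are uniform
with respect to the points involved. In an exponent, $C$ denotes a positive number which may
change from line to line. It depends neither on $\ep$, nor on the points, nor on any order
of differentiation or of expansion.

A point $x\in W^u$ with $|x|\leqslant\ep^{-1}$ is sent into $W^u_0$ by $\Phi^{-\ell}$ with
$\ell=O(|\log\ep|)$. So on this part of $W^u$, the normal and Riemannian distances agree up
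to a factor $\ep^{-C}$, and $f$ has H\"older norm at most $\ep^{-C}$. The \emph{height} of a
homoclinic point is the larger of its norms in $W^u$ and $W^s$. By section \ref{s:anosov},
any ball $B(x,\ep)\subset W^u$ with $|x|\leqslant\ep^{-1}$ contains a homoclinic point of
height at most $\ep^{-C}$.

We will use repeatedly that for polynomials of bounded degree, $\sup_{B(a,r)}|Q|$ is
comparable to $\max_\alpha|\partial^\alpha Q(a)|r^{|\alpha|}$. This has two consequences.
First, if $Q$ has norm $1$ modulo the constants and $|a|\leqslant\ep^{-1}$, its oscillation
on $B(a,\ep)$ is at least $\ep^C$. Second, we have the three balls inequality
\begin{equation}\label{eq:three}
\sup_{B(a,r^\theta r'^{1-\theta})}|Q|\leqslant\mathrm{const}\,
\Bigl(\sup_{B(a,r)}|Q|\Bigr)^\theta\Bigl(\sup_{B(a,r')}|Q|\Bigr)^{1-\theta},
\qquad0\leqslant\theta\leqslant1,
\end{equation}
where only the constant depends on the degree.

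\subsection{The algebra of the stable jets}

Evaluating $\cP^u$ on the stable leaves gives a graded algebra $\cA$ of locally H\"older,
finite functions on $W^u$. It contains $V$. A derivation $\partial\neq0$ of weight $w$ of
$\cA$ lifts to $\cP^u$. So by lemma \ref{l:formal}, $\langle\partial f,g\rangle$ is a nonzero
polynomial on $W^s$ vanishing at $p$. In particular $\partial f\neq0$.

It follows that the components of $f$ span $\mathfrak m/\mathfrak m^2$, where $\mathfrak m$
is the ideal of the elements of positive weight. Choose homogeneous components
$t=(t_1,\ldots,t_d)=\pi f$ forming a basis of $\mathfrak m/\mathfrak m^2$; here
$\pi:E\to\R^d$ is linear. By induction on the weight, they generate $\cA$. Write $f=\ff\circ t$
with $\ff:\R^d\to E$ polynomial. The derivations dual to the $t_i$ send $Q\circ t$ to
$\partial_iQ(0)$. So the linear map
\begin{equation}\label{eq:tau}
v\in\R^d\longmapsto\tau_v=\langle T_0\ff(v),g\rangle
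\end{equation}
is injective, and its values are polynomials on $W^s$ vanishing at $p$.

\subsection{Holonomy at a homoclinic point}

Let $z$ be a homoclinic point of height at most $\ep^{-1}$. The stable holonomy along $W^s$
is a map $H_z$ from $\{|x|\leqslant\ep^C\}\subset W^u$ to $W^u$ sending $p$ to $z$. It is
H\"older with constant $\ep^{-C}$, and so is its inverse. The unstable holonomy along $W^u$
gives a similar map $H_z'$ of $W^s$.

\begin{lem}\label{l:homo}
The functions $t_1,\ldots,t_d$ are algebraically independent. For $z$ as above there is an
automorphism $B_z$ of $E$ such that $\|B_z^{\pm1}\|\leqslant\ep^{-C}$ and
\begin{equation}\label{eq:Bz}
f(H_zx)=f(z)+B_zf(x)+O(\eta^\infty),\qquad|x|\leqslant\eta\leqslant\ep^C.
\end{equation}
The polynomial map $P_z=t(z)+\pi B_z\ff$ of $\R^d$ satisfies $\|(T_0P_z)^{-1}\|\leqslant\ep^{-C}$.
\end{lem}

\begin{proof}
By invariance, (\ref{eq:flat}) remains true, with a remainder $O(\eta^\infty)$, when one
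variable has norm at most $2\ep^{-1}$ and the other at most $\eta\leqslant\ep^C$. For
$|x|,|y|\leqslant\eta$, the area of the small rectangle with corners $z$, $H_zx$ and $H'_zy$ is
equal to $\Delta(H_zx,y)-\Delta(z,y)$, and also to $\Delta(x,H'_zy)-\Delta(x,z)$. Hence
\begin{equation}\label{eq:two}
\langle f(H_zx)-f(z),g(y)\rangle=\langle f(x),g(H'_zy)-g(z)\rangle+O(\eta^\infty).
\end{equation}
By (\ref{eq:La}), the values of $g$ on $\{|y|\leqslant\eta\}$ contain a basis whose dual basis is
$O(\eta^{-C})$, and the same is true for $f$. Using this for $g$, we obtain (\ref{eq:Bz}) with
an endomorphism $B(\eta)=O(\eta^{-C})$ in place of $B_z$. Using it for $f$, we see that
$B(\eta)-B(\eta')=O(\eta^\infty)$ when $\eta/2\leqslant\eta'\leqslant\eta$. So $B(\eta)$ has a limit
$B_z$, which satisfies (\ref{eq:Bz}) and $\|B_z\|\leqslant\ep^{-C}$.

Inserting (\ref{eq:Bz}) in (\ref{eq:two}) gives $g(H'_zy)=g(z)+B_z^*g(y)+O(\eta^\infty)$. So for
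a unit vector $v\in\R^d$,
$$\tau_v(H'_zy)-\tau_v(z)=\langle B_zT_0\ff(v),g(y)\rangle+O(\eta^\infty).$$
Take for $\eta$ a fixed power of $\ep$. The points $H'_zy$ fill a ball of radius $\ep^C$, on which
the polynomial $\tau_v$ oscillates by at least $\ep^C$. Thus $|B_zT_0\ff(v)|\geqslant\ep^C$.

By (\ref{eq:Bz}), $t\circ H_z-P_z\circ t$ vanishes to infinite order at $p$. So the components of
$(\ff\circ P_z-f(z)-B_z\ff)\circ t$ vanish to infinite order at $p$. They belong to $\cA$, hence
they are zero. Applying the derivations we get
$$T_{t(z)}\ff\circ T_0P_z=B_z\circ T_0\ff,$$
which proves the bound on $(T_0P_z)^{-1}$.

Let $Q$ be a polynomial such that $Q\circ t=0$. For the same reason $Q\circ P_z\circ t=0$, so that
$T_{t(z)}Q\circ T_0P_z=0$. Therefore the functions $(\partial_iQ)\circ t$ vanish at all the
homoclinic points, hence everywhere. By induction on the degree, $Q=0$.

Finally, $\ff\circ P_z=f(z)+B_z\ff$ is now an identity between polynomials. The image of the unit
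ball by $P_z$ contains $B(t(z),\ep^C)$. For a unit covector $\lambda\in E^*$, the polynomial
$\lambda\circ\ff$ is not constant, so it oscillates by at least $\ep^C$ on this ball. Hence
$|B_z^*\lambda|\geqslant\ep^C$.
\end{proof}

\subsection{Polynomial inequalities}

\begin{lem}\label{l:remez}
There is $C$ such that for any homoclinic point $z$ of height at most $\ep^{-1}$ and any
polynomial $Q$ on $\R^d$,
\begin{equation}\label{eq:remez}
\sup_{B(t(z),\ep^C)}|Q|\leqslant O(1)\sup_{B(z,\ep)}|Q\circ t|+O(\ep^\infty)\sup_{B(t(z),1)}|Q|.
\end{equation}
The implicit constants depend on the degree of $Q$, but $C$ does not. Furthermore
\begin{equation}\label{eq:nondeg}
\|v\|\leqslant\ep^{-C}\sup_{B(x,\ep)}|v|,\qquad v\in V,\quad|x|\leqslant\ep^{-1}.
\end{equation}
\end{lem}

\begin{proof}
Take $j$ equal to a large multiple of $|\log\ep|$, so that
$H_z\Phi^{-j}W^u_0\subset B(z,\ep)$. On $W^u_0$ we have
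$$t\circ H_z\circ\Phi^{-j}=P\circ t+O(\ep^\infty),\qquad P=P_z\circ(\pi\La^j\ff).$$
The map $P$ has bounded degree, and its coefficients are $O(\ep^{-C})$. So is $(T_0P)^{-1}$,
because the differential of $\pi\La^j\ff$ at $0$ is the $j$-th power of an invertible matrix.
Hence the image of the unit ball by $P$ contains $B(t(z),\ep^C)$. No nonzero polynomial vanishes
on $t(W^u_0)$. So in each degree, the sup norms on this set and on the unit ball are equivalent.
Applied to $Q\circ P$, this gives (\ref{eq:remez}). The elements of $V$ are polynomials in $t$ of
bounded degree, so (\ref{eq:nondeg}) follows by choosing a homoclinic point in $B(x,\ep/2)$.
\end{proof}

\section{The stable holonomy}\label{s:hol}

\subsection{Tame functions}

A smooth map $h$ depending on $\ep$ and defined on a ball of radius $\ep^C$ is \emph{tame}, with
exponent $C$, if $\partial^\alpha h=O(\ep^{-C(1+|\alpha|)})$ for all $\alpha$. For instance
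$\Phi^{\pm\ell}$ is tame when $\ell=O(|\log\ep|)$. At the cost of increasing the exponent, tameness
is preserved by composition, and by the implicit function theorem when the inverse of the relevant
differential is $O(\ep^{-C})$. The next lemma says that a function which is bounded on $t(W^u)$
cannot be large close to this set.

\begin{lem}\label{l:improve}
For any $C_0\geqslant1$ there is $C_1$ such that the following holds for all integers $k\geqslant1$.
Let $|x_0|\leqslant\ep^{-C_0}$, and let $h$ be a function on $B(t(x_0),\ep^{C_0})$ with
$\partial^\alpha h=O(\ep^{-C_0(k+|\alpha|)})$. Assume that $h\circ t=O(1)$ at the points of
$B(x_0,\ep^{C_0})$ where it is defined. Then
$$\partial^\alpha h=O(\ep^{-k/2-C_1|\alpha|})\quad\text{on }B(t(x_0),\ep^{C_1}).$$
\end{lem}

\begin{proof}
Let $Q$ be the Taylor polynomial of degree $k$ of $h$ at $t(x_0)$, and let $r_0=\ep^{2C_0}$.
On $B(t(x_0),r_0)$ we have $\partial^\alpha(h-Q)=O(r_0^{-|\alpha|})$ for all $\alpha$. Put
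$r_{i+1}=r_i^2$ and
$$\mu_i=1+\sup_{B(t(x_0),r_i)}|Q|,$$
so that $\mu_0=O(\ep^{-C_0k})$. With $\eta=r_i^C$, choose a homoclinic point $z$ of height at most
$\eta^{-1}$ such that $B(z,\eta)\subset B(x_0,r_i^2)$ and $t(B(z,\eta))\subset B(t(x_0),r_i^2)$.
By (\ref{eq:remez}), $Q=O(1)$ on $B(t(z),r_i^b)$, where $b>2$ is independent of $i$ and $k$. Apply
(\ref{eq:three}) to the balls centered at $t(z)$ with radii $r_i^b$, $2r_i^2$ and $r_i/2$. This gives
$$\mu_{i+1}=O(\mu_i^{1-\theta}),\qquad\theta=1/(b-1).$$
Choose $i$ with $C_0(1-\theta)^i\leqslant1/2$. Then $\mu_i=O(\ep^{-k/2})$, and the lemma holds with
$\ep^{C_1}=r_i$.
\end{proof}

\subsection{Neighboring plaques}

Consider two unstable plaques $U$ and $U'$ of a fixed small size, both contained in
$\{x\in W^u:|x|\leqslant\ep^{-C}\}$. Assume that they are $O(\ep)$-close in $\Ci$. In suitable Darboux
coordinates,
$$U=\{\xi=0\},\qquad U'=\{\xi=\ep\nabla\phi(q)\},$$
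and the stable plaque through $x\in U$ is $\{q=\nabla G_x(\xi)\}$, with $G_x(0)=0$. The functions
$\phi$ and $G_x$ are bounded in $\Ci$. Let $H:U\to U'$ be the stable holonomy and
$$S(x)=\crit\bigl(G_x(\xi)+\ep\phi(q)-q\cdot\xi\bigr).$$
The increments of $S$ are the areas of the rectangles between $U$ and $U'$. We enlarge the plaques
slightly whenever needed.

\begin{prop}\label{pr:close}
Let $u$ be either $S$ or a component of $f\circ H$. Then there is $v\in V$ such that
$u=v+O(\ep^\infty)$ on $U$.
\end{prop}

\begin{proof}
Fix $x_0\in U$. We first compare $u$ with a smooth function of $t$.

\begin{lem}\label{l:reg}
For any $N$ there is a tame function $h_N$ near $t(x_0)$, with an exponent independent of $N$,
such that $u=h_N\circ t+O(\ep^N)$ on $B(x_0,\ep^C)$.
\end{lem}

\begin{proof}
Let $r$ be such that $f$ comes from a smooth map on $J^u_r$. For $0\leqslant\sigma\leqslant\ep$, let
$Y(x,\sigma)$ be the vector formed by the critical value of $G_x(\xi)+\sigma\phi(q)-q\cdot\xi$ and
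by the $r$-jet of the stable plaque of $x$ at its intersection with $\{\xi=\sigma\nabla\phi(q)\}$.
Its derivatives with respect to $\sigma$ are uniformly bounded, so
$$Y(x,\ep)=\sum_{k<N}\ep^kY_k(x)+O(\ep^N),\qquad Y_k=O(1).$$

Over $W^u_0$, each Taylor coefficient of the stable leaf of $x$ is a smooth function of the normal
coordinates of its jet, and these are polynomials in $t(x)$. By Borel's lemma there is a smooth family
of Lagrangian germs $D_s$ based on $W^u$, defined for $s$ in a neighborhood of $t(W^u_0)$, such that
$D_{t(x)}$ is tangent to infinite order to the stable leaf of $x$. Choose $\ell=O(|\log\ep|)$ such that
$\Phi^{-\ell}U\subset W_0^u$. For $s$ near $t(x_0)$, the germs $\Phi^\ell D_{\pi\La^\ell\ff(s)}$ are given
by a tame generating function $\tilde G(s,\xi)$, and $\tilde G(t(x),\cdot)$ has the same Taylor series
as $G_x$. Repeating the definition of $Y$ with $\tilde G$, we get a tame function of $(s,\sigma)$. Its
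Taylor coefficients $\tilde Y_k(s)$ at $\sigma=0$ satisfy
$$Y_k=\tilde Y_k\circ t,\qquad\partial^\alpha\tilde Y_k=O(\ep^{-C_0(k+1+|\alpha|)}).$$
By lemma \ref{l:improve}, $\partial^\alpha\tilde Y_k=O(\ep^{-(k+1)/2-C_1|\alpha|})$ on
$B(t(x_0),\ep^{C_1})$. Therefore $\sum_{k<N}\ep^k\tilde Y_k$ is tame, with an exponent independent of $N$.

Now $S$ is a component of $Y(\cdot,\ep)$. And since $f=\La^{-\ell}f\circ\Phi^{-\ell}$, the map $f\circ H$
is a tame function of $Y(\cdot,\ep)$. We conclude by composition.
\end{proof}

Next let $z\in U$ be a homoclinic point whose height is bounded by a fixed power of $\ep^{-1}$. Then
$z'=H(z)$ has the same property, and $H=H_{z'}H_z^{-1}$ near $z$. By (\ref{eq:Bz}) and (\ref{eq:flat}),
we have on $B(z,\ep^C)$
\begin{align*}
f\circ H&=f(z')+B_{z'}B_z^{-1}\bigl(f-f(z)\bigr)+O(\ep^\infty),\\
S&=S(z)+\bigl\langle B_z^{-1}\bigl(f-f(z)\bigr),g(z')-g(z)\bigr\rangle+O(\ep^\infty).
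\end{align*}
So on this ball $u=v+O(\ep^\infty)$, where $v=\mathsf v\circ t\in V$ has norm $O(\ep^{-C})$.

We extend this equality to a ball centered at $x_0$. Let $C_2$ be the exponent in lemma \ref{l:reg} and
$\rho=\ep^{4C_2}$. Choose $z$ well inside the ball of that lemma, with $|t(z)-t(x_0)|\leqslant\rho$. On
$B(t(z),\rho^{1/2})$, the function $h_N-\mathsf v$ is $O(\ep^{-C})$ and differs by $O(\ep^N)$ from a Taylor
polynomial $Q$ of sufficiently high degree. By (\ref{eq:remez}), $Q=O(\ep^N)$ on $B(t(z),\ep^C)$. By
(\ref{eq:three}), $Q=O(\ep^{\theta N-C})$ on $B(t(z),2\rho)$, with $\theta>0$ independent of $N$. Since $N$
is arbitrary, $u=v+O(\ep^\infty)$ on $B(x_0,\ep^C)$.

Finally, any two points of $U$ are joined by a chain of $O(\ep^{-C})$ such balls, two consecutive ones
containing a common ball of radius $\ep^C$. By (\ref{eq:nondeg}), the corresponding elements of $V$ differ by
$O(\ep^\infty)$. So a single $v$ works on $U$.
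\end{proof}

\subsection{Exact finiteness}

\begin{theo}\label{th:exact}
On the universal cover $\tilde M$ there are continuous maps $\tilde f:\tilde M\to E$ and
$\tilde g:\tilde M\to E^*$, constant on the stable and on the unstable leaves respectively, with the
following properties. Any small rectangle with an unstable side from $x$ to $x'$ and a stable side from
$y$ to $y'$ has area
\begin{equation}\label{eq:exact}
\langle\tilde f(x')-\tilde f(x),\tilde g(y')-\tilde g(y)\rangle.
\end{equation}
Each deck transformation changes $\tilde f$ and $\tilde g$ by affine maps of $E$ and $E^*$.
\end{theo}

\begin{proof}
Consider a small box $\mathcal U\times\mathcal S$ of the local product structure. The unstable plaques
contained in $W^u$ are dense in it. By (\ref{eq:nondeg}), restriction to such a plaque $U$ identifies $V$
with a space $V_U$ of bounded continuous functions on $\mathcal U$.

Fix two such plaques $U$ and $U'$. By section \ref{s:anosov} they are joined by a chain
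$U=U_0,U_1,\ldots,U_I=U'$ with $I\leqslant\ep^{-C}$, such that proposition \ref{pr:close} applies to any two
consecutive plaques. By this proposition and (\ref{eq:nondeg}), every element of $V_{U_{i+1}}$ with sup norm
$1$ is within $O(\ep^\infty)$ of $V_{U_i}$. Summing these errors, every such element is within $O(\ep^\infty)$
of $V_U$. In the same way the function $S$ of each pair $(U_i,U_{i+1})$ is within $O(\ep^\infty)$ of $V_U$,
and so is the sum of these functions. Letting $\ep\to0$, we find that $V_{U'}=V_U$ and that the area of the
rectangle between $U$ and $U'$, as a function of one stable side, belongs to $V_U$. By continuity, the last
assertion holds for any two unstable plaques of the box.

Thus each box carries a space of functions constant on the stable plaques. By (\ref{eq:nondeg}), restriction
to a smaller box is an isomorphism. We obtain a locally constant sheaf on $M$, which becomes constant on
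$\tilde M$. Let $\tilde f$ be such that its components form with $1$ a basis of the global sections. In a box,
the areas are of the form $\langle\tilde f(x')-\tilde f(x),\gamma(y,y')\rangle$ for a unique $\gamma$, which is
continuous and additive. So $\gamma(y,y')=\tilde g(y')-\tilde g(y)$, where $\tilde g$ is locally unique up to a
constant and hence extends to $\tilde M$. A deck transformation preserves the sheaf and the areas, which gives
the last assertion.
\end{proof}

This theorem concerns only the foliations, so it holds for $\Phi$ and not only for a power of it.

\section{Rigidity}\label{s:rig}

\subsection{Topology of the manifold}

\begin{prop}\label{pr:top}
Assume (A). Then $M$ is diffeomorphic to a flat manifold $\R^{2n}/\Pi$, and there is a $\Pi$-equivariant
homeomorphism $h$ of $\R^{2n}$ conjugating a lift of $\Phi$ to an affine map, with hyperbolic linear part $A$.
Furthermore, if $\R^{2n}=E^+\oplus E^-$ is the splitting into the unstable and stable spaces of $A$, there is
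a bilinear form $b$ on $E^+\times E^-$ such that the area (\ref{eq:exact}) is
$$b\bigl(h(x')-h(x),h(y')-h(y)\bigr).$$
\end{prop}

\begin{proof}
On $\tilde M$, keep the parallel transport of $L$ along the unstable paths. Along a stable path from $y$ to
$y'$, multiply it by $\exp(\pm i\langle\tilde f(y),\tilde g(y')-\tilde g(y)\rangle)$. By (\ref{eq:exact}), for one
choice of sign the holonomy around every small rectangle is trivial. So the pull-back of $L$ to $\tilde M$ has
a continuous flat structure and is topologically trivial.

Since $TM$ has a continuous Lagrangian subbundle, $2c_1(M)=0$. By the Beauville--Bogomolov theorem \cite{Be},
$M$ has a Ricci-flat K\"ahler metric for which $\tilde M$ is the product of a flat complex vector space and a
compact simply connected K\"ahler manifold $Y$. The restriction of $L$ to $Y$ is both positive and topologically
trivial, so $Y$ is a point and $M$ is flat.

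A lift $\tilde\Phi$ normalizes $\Pi$, so it descends to the torus defined by the translation lattice of $\Pi$. By
Bieberbach's theorem, the automorphism of $\Pi$ it induces is the conjugation by an affine map $\alpha$. By the
theorem of Franks and Manning \cite{Fr,Ma}, the linear part of $\alpha$ is hyperbolic and $h\tilde\Phi=\alpha h$ for
a homeomorphism $h$ at bounded distance from the identity. The point $h(x)$ is the only one whose $\alpha$-orbit
stays at bounded distance from the orbit of $x$. Hence $h$ commutes with $\Pi$.

Through $h$, the components of $\tilde f$ become functions on $E^+$. With $1$ they span a finite dimensional space
invariant under translation by the projection of the lattice. This projection is dense, so the space is invariant
under all translations, and convolution with an approximate identity shows that it consists of smooth functions.
The same holds for $\tilde g$. So $b=\langle d\tilde f,d\tilde g\rangle$ is a smooth tensor field in the affine
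coordinates. Being the mixed derivative of the area, it is invariant under the lattice and under $\alpha$.

Such a tensor field is constant. Indeed, its Fourier coefficients satisfy
$|\hat b(\nu)|\leqslant e^{Cj}|\hat b({}^t\!A^j\nu)|$. For a nonzero $\nu$ in the dual lattice, $|{}^t\!A^j\nu|$ grows
exponentially, and the rapid decay of $\hat b$ gives $\hat b(\nu)=0$.
\end{proof}

\subsection{Smoothness of the conjugacy}

\begin{theo}\label{th:main}
Let $\Phi$ be a $\Ci$ Anosov symplectomorphism of a compact connected K\"ahler manifold, lifted to a prequantum
bundle. The following assertions are equivalent.
\begin{itemize}
\item $\Phi$ is affine.
\item There is $C$ such that $N_m\leqslant e^{Cm}$ for all $m\geqslant1$.
\item Condition (A) holds.
\end{itemize}
\end{theo}

\begin{proof}
By proposition \ref{pr:affine}, it remains to prove that (A) implies the first assertion. Take an unstable plaque
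$U=\{\xi=0\}$ centered at $x_0$ and a vector $v\in E^-$. For small $s$, the plaque $h^{-1}(h(U)+sv)$ is a graph
$\{\xi=\nabla\phi_s(q)\}$ with $\phi_s(x_0)=0$. The functions $\phi_s$ are bounded in $\Ci$ and tend to $0$ with $s$.
Put $\lambda(x)=b(h(x)-h(x_0),v)$. Expressing the area of the rectangles between the two plaques as a critical
value, we get
$$\|\phi_s-s\lambda\|_{\mathcal C^0}=O\bigl(\|\phi_s\|_{\mathcal C^1}^2\bigr)
=O\bigl(\|\phi_s\|_{\mathcal C^0}^{3/2}\bigr),$$
the last equality by interpolation. So $\|\phi_s\|_{\mathcal C^0}=O(s)$ and
$\|\phi_s/s-\lambda\|_{\mathcal C^0}=O(|s|^{1/2})$. On the other hand $\phi_s/s$ is $O(1/s)$ in every $\mathcal C^r$
norm. Interpolating between $s$ and $s'\in[s/2,s]$ and summing over the dyadic intervals, we find that $\phi_s/s$
converges to $\lambda$ in $\Ci$, uniformly with respect to $U$.

If $\lambda=0$, the same estimate gives $\phi_s=0$, so $v=0$. Hence $b$ is nondegenerate, and $h$ is uniformly
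smooth along the unstable leaves. By symmetry it is uniformly smooth along the stable leaves, so it is smooth by
Journ\'e's lemma \cite{Jo}.

The curve $s\mapsto h^{-1}(h(x_0)+sv)$ lies in the stable leaf of $x_0$ and has $\xi$-coordinate
$s\nabla\lambda(x_0)+o(s)$. So it is differentiable at $0$, and $v$ is in the range of $T_{x_0}h$. The same holds for
$v\in E^+$. Thus $h$ is a diffeomorphism. Finally $h_*\om$ is a smooth invariant tensor field, so it is constant.
\end{proof}

The K\"ahler structure was used only to identify the manifold. So the theorem also holds for any prequantized
symplectic form on a torus.

\section{Quantization}\label{s:quant}

\subsection{Adapted half-form bundles}

We use the notations of \cite{Ch}. Let $(\delta,\varphi)$ be a generalized half-form bundle, where $\varphi$ is an
isomorphism from $\delta^{\otimes2p}$ to $(\wedge^{n,0}T^*M)^{\otimes p}$ for some integer $p\geqslant1$. We say that it
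is \emph{adapted} to $\Phi$ if $\delta$ has a continuous unit section $s$ such that $\varphi(s^{2p})$ is real on the
unstable distribution $E^u$.

For a cat map the trivial bundle is adapted. In general, $(\wedge^{n,0}T^*M)^{\otimes2}$ has a continuous section which
is positive on $E^u$. A smooth approximation of it makes the trivial bundle an adapted half-form bundle with $p=2$,
and the proof below shows that $\Phi$ lifts to it.

\begin{lem}\label{l:index}
If $\delta$ is adapted, the number $\iota_{x,m}$ in (\ref{eq:trace}) does not depend on $x$.
\end{lem}

\begin{proof}
Let $\lambda$ be a real Lagrangian subspace of a symplectic vector space. Restriction to $\lambda$ identifies the canonical
lines of all the positive polarizations. The map $\Psi_{E_a,E_b}$ of \cite[section 1.1]{Ch} becomes a nonzero number
$\theta_\lambda(E_a,E_b)$. Let $\theta_\lambda^{1/2}$ be its continuous square root equal to $1$ on the diagonal. By the
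definition of $\zeta$,
$$\theta_\lambda^{1/2}(E_a,E_c)=\zeta^{1/2}(E_a,E_b,E_c)\,\theta_\lambda^{1/2}(E_b,E_c)\,\theta_\lambda^{1/2}(E_a,E_b).$$
For a half-form automorphism $\Psi$ above $\Phi$, set
$$\hat\Psi(x)=\theta^{-1/2}_{E^u_{\Phi(x)}}\bigl(T_x\Phi(T^{1,0}_xM),T^{1,0}_{\Phi(x)}M\bigr)\Psi(x).$$
By the previous identity, $\Psi\mapsto\hat\Psi$ turns the product of half-form morphisms into the usual composition.
The condition defining a half-form automorphism says that $\hat\Psi^{\otimes2p}$ is the natural action on
$(\wedge^n(E^u)^*)^{\otimes p}\otimes\C$. This action is real, so $\hat\Psi s=c\,s\circ\Phi$ with $c^{2p}$ real. Hence the
continuous function $c/|c|$ is a constant $\iota$.

At a fixed point of $\Phi^m$, let $(g,z)$ be the element of the metaplectic group defined by the $m$-th power of $\Psi$.
Write $\lambda=E^u_x$ and $\theta=\theta_\lambda(gT^{1,0}_xM,T^{1,0}_xM)$. We have shown that
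$z\theta^{-1/2}\in\iota^m\R_+$. By \cite[proposition 2.2.1 and section 3]{Ch}, $\iota_{x,m}$ is the phase of
$z\det^{1/2}(\frac12\id+iA(g))$. So it suffices to prove that
$$\theta^{1/2}\det{}^{1/2}\bigl(\tfrac12\id+iA(g)\bigr)>0$$
for every hyperbolic $g$ with unstable space $\lambda$. The square of this number is real by the same proposition, so its
argument is locally constant. Every such $g$ can be deformed to one acting on $\lambda\oplus j\lambda$ as
$\mu O\oplus\mu^{-1}O$, with $\mu>1$ and $O$ orthogonal. For these elements, \cite[section 2.5]{Ch} shows that the second
factor is positive and that $\theta$ is real. Letting $\mu\to1$ gives $\theta^{1/2}>0$.
\end{proof}

\subsection{Characters and spectrum}

By \cite[theorems 5.2.1 and 5.3.1]{Ch}, the class $U(\Phi_L,\Psi)$ of the unitary quantizations of $(\Phi_L,\Psi)$ is not
empty, and its elements satisfy (\ref{eq:trace}) for every $m$.

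\begin{theo}\label{th:spec}
Let $\Phi$ be as in theorem \ref{th:main}, let $\delta$ be adapted and let $(T_k)\in U(\Phi_L,\Psi)$.
\begin{itemize}
\item $\Phi$ is affine if and only if there is $C$ such that for any $m$, the sequence $k\mapsto|\Tr (T_k^m)|$ is the sum
of a sequence tending to $0$ and a periodic sequence of period at most $e^{Cm}$.
\item Let $(T'_k)$ be a quantization of an affine Anosov map $\Phi'$ of a K\"ahler manifold $M'$. Assume that for large
$k$, the spectra of $T_k$ and $T'_k$, counted with multiplicity, agree up to a rotation. Then $M$ is finitely covered by a
torus and $\Phi$ is affine.
\end{itemize}
\end{theo}

\begin{proof}
If $N_m$ is finite, then by (\ref{eq:trace}) the sequence $|\Tr (T_k^m)|$ is asymptotic to a sequence of period $N_m$,
whatever the half-form bundle. Conversely, by lemma \ref{l:index},
$$|\Tr (T_k^m)|^2=\sum_{x,y}c_xc_y\,(u_{x,m}/u_{y,m})^k+O(k^{-1}),\qquad c_x>0.$$
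So the mean value over $k$ of $|\Tr (T_k^m)|^2\nu^{-k}$ is positive for each $\nu=u_{x,m}/u_{y,m}$. If the sequence is
asymptotic to one of period $P$, then $\nu^P=1$, so that $N_m\leqslant P$. The first assertion follows from theorem
\ref{th:main}. Under the second assumption $|\Tr (T_k^m)|=|\Tr (T_k'^m)|$ for large $k$, and we apply proposition
\ref{pr:affine} to $\Phi'$.
\end{proof}

The proof uses only that $|\Tr (T_k^m)|-|\Tr (T_k'^m)|$ tends to $0$ for each $m$. So it is enough that the eigenvalues
match up to $o(k^{-n})$.

\appendix

\section{Optimality of the bound}\label{s:app}

\subsection{Skew products on the four-torus}

\begin{prop}\label{pr:sharp}
Let $(K_m)$ be a sequence such that $\frac1m\log K_m\to\infty$. There is a $\Ci$ Anosov symplectomorphism of the
four-torus, lifted to a prequantum bundle, which is not affine and satisfies $N_m\leqslant K_m$ for large $m$.
\end{prop}

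\begin{proof}
Let $A\in\operatorname{Sl}(2,\Z)$ be hyperbolic and $d_m=2\det(\id-A^m)^2$. Endow $\R^4/\Z^4$ with
$\om=2\pi\sum dq_i\wedge d\xi_i$. For $\psi\in\Ci(\R^2/\Z^2)$, the symplectomorphism
$$\Phi_\psi(q,\xi)=\bigl(Aq,{}^t\!A^{-1}(\xi+\nabla\psi(q))\bigr)$$
is Anosov, its differential being block triangular with constant hyperbolic diagonal blocks. It is the product of the
linear map $\Phi_0$ and of a Hamiltonian flow, so it lifts to a prequantum bundle. Along the path $\Phi_{s\psi}$, a
periodic point keeps its coordinate $q$. By the first variation of the action, its phase is multiplied by
$\exp(\pm2i\pi s\,\psi_m(q))$, where $\psi_m=\sum_{j<m}\psi\circ A^j$.

Choose a nondecreasing sequence $Q_m$ of powers of $2$, such that $\frac1m\log Q_m\to\infty$ and $d_mQ_m\leqslant K_m$ for
large $m$. The periodic points of $A$ of period at most $m$ are rational with exponentially bounded denominators, so
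their mutual distances are at least $e^{-Cm}$. Start from $\psi=0$. For $m=2,3,\ldots$, add a bump of radius $e^{-Cm}/2$ and
height at most $1/Q_m$ at one point of each orbit of minimal period $m$, so that $\psi_m$ becomes an odd multiple of
$1/Q_m$ on this orbit. This does not affect the previous steps, and the series converges in $\Ci$.

By proposition \ref{pr:affine} applied to $\Phi_0$, the integer $N_m$ of $\Phi_\psi$ divides $d_mQ_m$. Since $\psi(0)=0$, we
also have that $Q_m$ divides $d_mN_m$ for large $m$. So $N_m$ is not exponentially bounded, and $\Phi_\psi$ is not affine.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDKL} P. B\'alint, J. De Simoi, V. Kaloshin and M. Leguil. Marked length spectrum, homoclinic orbits and the
geometry of open dispersing billiards. \emph{Comm. Math. Phys.} 374, 2020.

\bibitem{Be} A. Beauville. Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle.
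\emph{J. Differential Geom.} 18, 1983.

\bibitem{BL} Y. Benoist and F. Labourie. Sur les diff\'eomorphismes d'Anosov affines \`a feuilletages stable et instable
diff\'erentiables. \emph{Invent. Math.} 111, 1993.

\bibitem{BP} E. Bombieri and J. Pila. The number of integral points on arcs and ovals. \emph{Duke Math. J.} 59, 1989.

\bibitem{Bo} \'E. Borel. Sur une application d'un th\'eor\`eme de M. Hadamard. \emph{Bull. Sci. Math.} 18, 1894.

\bibitem{Ch} L. Charles. A Lefschetz fixed point formula for symplectomorphisms. \emph{J. Geom. Phys.} 60, 2010.

\bibitem{DG} J. DeWitt and A. Gogolev. Dominated splitting from constant periodic data and global rigidity of Anosov
automorphisms. arXiv:2309.07323.

\bibitem{FND} F. Faure, S. Nonnenmacher and S. De Bi\`evre. Scarred eigenstates for quantum cat maps of minimal periods.
\emph{Comm. Math. Phys.} 239, 2003.

\bibitem{Fr} J. Franks. Anosov diffeomorphisms on tori. \emph{Trans. Amer. Math. Soc.} 145, 1969.

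\bibitem{Go} A. Gogolev. Higher-order asymptotic formulae for periodic orbits of 3-dimensional volume-preserving Anosov
flows and the Foulon conjecture. arXiv:2610.31823.

\bibitem{GR} A. Gogolev and F. Rodriguez Hertz. Symplecto-rigidity and bootstrap for Anosov symplectomorphisms and contact
Anosov flows. arXiv:2609.10769.

\bibitem{HB} J. H. Hannay and M. V. Berry. Quantization of linear maps on a torus -- Fresnel diffraction by a periodic
grating. \emph{Phys. D} 1, 1980.

\bibitem{HK} S. Hurder and A. Katok. Differentiability, rigidity and Godbillon--Vey classes for Anosov flows.
\emph{Publ. Math. IH\'ES} 72, 1990.

\bibitem{JX} Z. Ji and J. Xie. Homoclinic orbits, multiplier spectrum and rigidity theorems in complex dynamics.
\emph{Forum Math. Pi} 11, 2023.

\bibitem{Jo} J.-L. Journ\'e. A regularity lemma for functions of several variables. \emph{Rev. Mat. Iberoamericana} 4, 1988.

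\bibitem{KSW} B. Kalinin, V. Sadovskaya and Z. Wang. Global smooth rigidity for toral automorphisms. arXiv:2407.13877.

\bibitem{KH} A. Katok and B. Hasselblatt. \emph{Introduction to the modern theory of dynamical systems}. Cambridge
University Press, 1995.

\bibitem{Ke} J. P. Keating. The cat maps: quantum mechanics and classical motion. \emph{Nonlinearity} 4, 1991.

\bibitem{KR} P. Kurlberg and Z. Rudnick. Hecke theory and equidistribution for the quantization of linear maps of the torus.
\emph{Duke Math. J.} 103, 2000.

\bibitem{Ma} A. Manning. There are no new Anosov diffeomorphisms on tori. \emph{Amer. J. Math.} 96, 1974.

\bibitem{OA} OpenAI. Entropy equality and local symmetry in negative curvature. Preprint, 2026.

\bibitem{Pl} W. Ple\'sniak. Markov's inequality and the existence of an extension operator for $C^\infty$ functions.
\emph{J. Approx. Theory} 61, 1990.

\bibitem{St} S. Sternberg. Local contractions and a theorem of Poincar\'e. \emph{Amer. J. Math.} 79, 1957.

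\bibitem{TZ} M. Tsujii and Z. Zhang. Smooth mixing Anosov flows in dimension three are exponentially mixing.
\emph{Ann. of Math.} 197, 2023.

\end{thebibliography}

\end{document}
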